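\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Aff}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_q}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\OK}{\mathcal{O}}
\newcommand{\eps}{\epsilon}
\newcommand{\pD}{{}^{p}D}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\ceil}[1]{\lceil #1\rceil}

\begin{document}

\title{Linnik's microsquare conjecture over large finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Linnik's conjecture on sums of two squares and a microsquare over $\mathbb{F}_q[t]$, for odd $q$ large in terms of the exponent. If $q\ge 2^{32/\epsilon}$, then every polynomial of large degree $n$ that satisfies a necessary parity condition equals $x^2+y^2+z^2$ with $\deg x,\deg y\le\lceil n/2\rceil$ and $\deg z<\epsilon n$. We also count the solutions asymptotically. The proof compares the cohomology of divisor varieties over short and long intervals in a linear range of degrees.
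\end{abstract}

\maketitle

\section{Introduction}

Linnik \cite[Chapter~XI]{Lin} conjectured that for each $\eps>0$, every large odd square-free integer $N\not\equiv 7\bmod 8$ can be written as
\[
N=x^2+y^2+z^2\qquad\text{with}\qquad \abs{z}\le N^\eps .
\]
Equivalently, a very thin band around the equator of the sphere should contain a lattice point. Results are of two kinds.
\begin{itemize}
\item For almost all $N$, the conjecture holds in a strong form, by Wooley \cite{Woo} and Sun--Zhao \cite{SZ}.
\item For individual $N$, equidistribution on the sphere (Duke \cite{Duk}, Golubeva--Fomenko) gives $z=o(N^{1/2})$. For $N\equiv3\bmod 8$, Humphries and Radziwi\l\l{} \cite[\S1.2]{HR} obtain any exponent above $4/9$, and any exponent above $1/3$ under the generalized Lindel\"of hypothesis.
\end{itemize}
Over $\FF_q[t]$ the Riemann hypothesis is a theorem, and Altu\u{g} and Tsimerman \cite{AT} used it to prove an analog of Duke's theorem on ternary forms. We know of no published work on Linnik's problem in this setting, but the spectral argument of \cite{HR} would be expected to stop at $1/3$. The purpose of this paper is to reach every positive exponent, for large fixed $q$.

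Let $q$ be an odd prime power, let $\OK=\FF_q[t]$, and let $\OK_{<r}$ be the set of polynomials of degree $<r$. An \emph{interval of length $r$} is a set $I=z_0+\OK_{<r}$. It has $q^r$ elements. We study
\begin{equation}\label{EQ:main}
x^2-\alpha y^2+Bz^2=D,\qquad \deg x,\ \deg y\le\ceil{n/2},
\end{equation}
where $\alpha\in\FF_q^\times$, where $B\in\OK$ has degree $b\in\{0,1\}$, and where $D\in\OK$ has degree $n\ge2$ and is coprime to $B$. Sums of three squares correspond to $(\alpha,B)=(-1,1)$. For $\alpha$ a non-square and $B=t$, the form is anisotropic at infinity, like the sphere over $\mathbb{Z}$.

Put $\eta=1$ if $\alpha$ is a square, and $\eta=-1$ otherwise. If $\eta=-1$, then nonzero values of $x^2-\alpha y^2$ have even degree. So $\eta^n=1$ is necessary for a solution with $\deg(Bz^2)<n$.

Let $m=\ceil{(n-b)/2}$. Call an interval $I=z_0+\OK_{<r}$ \emph{non-polar} if
\[
1\le r\le m,\qquad \deg(Bz_0^2)\le n,\qquad \deg(D-Bz_0^2)=n.
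\]
For example, $\OK_{<r}$ is non-polar for $1\le r\le m$. Let $N(D,I)$ be the number of solutions of \eqref{EQ:main} with $z\in I$. Finally, let
\[
\rho(u)=\#\{z\bmod u: Bz^2\equiv D\bmod u\},\qquad
G(T)=(1-qT)\sum_{u\text{ monic}}\rho(u)T^{\deg u}.
\]
If $BD$ is not a constant times a square, then $G$ is a rational function with no pole in $\abs{T}<1$ (Lemma~\ref{LEM:G}). All implied constants in this paper are absolute.

\begin{theorem}\label{THM:main}
Suppose that $\eta^n=1$ and that $BD$ is not a constant times a square. Let $\nu=1$ if $n$ is even, and $\nu=2$ if $n$ is odd. Then for every non-polar interval $I$ of length $r$,
\[
N(D,I)=\mathfrak{S}\,q^r+O(64^n q^{3r/4+2}),
\qquad\text{where}\quad
\mathfrak{S}=\nu\,(q-\eta)\,G(\eta/q)\ge 3^{-n}.
\]
\end{theorem}

For $B=1$ and square-free $D$, we have $G(\eta/q)=(1-q^{-1})L(1,\chi_{\alpha D})$, as Gauss's three-squares formula suggests. The following consequence is the analog of Linnik's conjecture. It does not require $D$ to be square-free.

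\begin{corollary}\label{COR:linnik}
Let $0<\eps\le\frac12$, let $q\ge2^{32/\eps}$ be odd, and let $n$ be sufficiently large in terms of $\eps$, with $\eta^n=1$. Then for every $D$ of degree $n$ coprime to $B$, equation \eqref{EQ:main} has a solution with $\deg z<\eps n$. If $BD$ is not a constant times a square, then moreover
\[
N(D,I)=\bigl(1+O(2^{72/\eps}(3/4)^n)\bigr)\,\mathfrak{S}\,q^r
\]
for every non-polar interval $I$ of length $r\ge\floor{\eps n}$.
\end{corollary}

The restriction on $q$ is needed in our proof. For a given $q$ we get the exponent $32/\log_2q$, and the problem of letting $\eps\to0$ with $q$ fixed remains open. We also say nothing about small caps, as opposed to bands.

The same argument evaluates divisor sums of a quadratic polynomial over ranges much shorter than its coefficients. Let $\tau(f)$ be the number of monic divisors of $f$.

\begin{theorem}\label{THM:divisor}
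Suppose that $BD$ is not a constant times a square. Then for every non-polar interval $I$ of length $r$,
\[
\sum_{z\in I}\tau(D-Bz^2)=\Bigl((n+1)G(1/q)-\frac2q\,G'(1/q)\Bigr)q^r+O(64^nq^{3r/4+1}).
\]
\end{theorem}

When $r=m$, both theorems follow from the hyperbola method, as in Hooley's work \cite{Hoo63} over $\mathbb{Z}$. The new ingredient is Theorem~\ref{THM:general}, which says that divisor functions of $F(z)$ have nearly the same mean on a short interval as on the long one. It applies to polynomials $F$ of any degree, in any characteristic.

We follow the familiar strategy of controlling cohomology in a linear range of degrees and bounding the remaining Betti numbers exponentially; see \cite{EVW}, and see \cite{ST} for an application to Duke's theorem. The closest earlier work is Sawin's \cite{Saw}, which treats linear $F$. Sawin shows that the relevant complete intersection has a small singular locus, and then adapts Katz's appendix to \cite{Hoo91}. The varieties we meet are instead singular in bounded codimension. We do not analyze their singularities. We show by polynomial division that, outside a set of large codimension, the singularities are the same for short and long intervals.

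The general result is stated in \S\ref{SEC:framework} and proved in \S\ref{SEC:analysis}. The results above are deduced in \S\ref{SEC:quadratic}.

\section{General framework}\label{SEC:framework}

In this section and the next, $q$ is any prime power. Let
\[
F(t,Z)=\sum_{j=0}^d a_j(t)Z^j\in\OK[Z],\qquad d\ge2,
\]
where $a_0$ is monic of degree $n$ and $a_d\ne0$ has degree $b<n$. Put
\[
w=(n-b)/d,\qquad m=\ceil{w}.
\]
Give $t$ weight $1$ and $Z$ weight $w$. Let $F_0$ be the sum of the terms of $F$ of weight $n$. We make two assumptions.
\begin{enumerate}
\item \emph{Condition W} (weights): $\deg a_j+jw\le n$ for all $j$.
\item \emph{Condition S} (separability): the discriminant of $F_0$ with respect to $Z$ is nonzero.
\end{enumerate}
Since $m-1<w$, Condition~W shows that $F(z)=F(t,z(t))$ is monic of degree $n$ whenever $\deg z<m$.

Fix integers $n_1,\dots,n_k\ge0$ with sum $n$, and write $\bm n=(n_1,\dots,n_k)$. Let $\tau_{\bm n}(f)$ be the number of factorizations $f=u_1\cdots u_k$ with $u_j$ monic of degree $n_j$. Fix an interval $I=z_0+\OK_{<r}\subseteq\OK_{<m}$ with $1\le r\le m$, and put
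\[
\kappa=m-r,\qquad \theta=\frac{r-1-b}{d},\qquad \delta=\max(k,d).
\]

\begin{theorem}\label{THM:general}
Assume Conditions~W and~S. Then
\[
\biggl\lvert q^{-r}\sum_{z\in I}\tau_{\bm n}(F(z))-q^{-m}\sum_{z\in\OK_{<m}}\tau_{\bm n}(F(z))\biggr\rvert
\le 24\,(\delta+2)^{2n+m}\,q^{(1-\theta)/2}.
\]
\end{theorem}

Let $X$ be the affine $\FF_q$-scheme of tuples $(z,u_1,\dots,u_k)$ with $\deg z<m$, with $u_j$ monic of degree $n_j$, and with $u_1\cdots u_k=F(z)$. Let $X_I\subseteq X$ be the subscheme where $\deg(z-z_0)<r$. The two sums in Theorem~\ref{THM:general} are $\#X_I(\FF_q)$ and $\#X(\FF_q)$.

Fix a prime $\ell\nmid q$. Cohomology is taken over $\Fbar$, with coefficients in $\Ql$ unless stated otherwise.

\begin{theorem}\label{THM:cohomology}
Assume Conditions~W and~S. For every $i>2r+3-\theta$, there is a Frobenius-equivariant isomorphism
\[
H^i_c(X_I\times\Gm)\cong H^{i+2\kappa}_c(X\times\Gm)(\kappa).
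\]
\end{theorem}

\begin{remark}
The scheme $X_I\times\Gm$ has dimension $r+1$, so Theorem~\ref{THM:cohomology} covers about $r/d$ of its top degrees. We do not compute either side. Accordingly, Theorem~\ref{THM:general} gives an asymptotic formula only when the long sum can be evaluated by other means.
\end{remark}

\section{Geometric analysis}\label{SEC:analysis}

We first place both intervals in a cone. Let $A=\Aff^m\times\Aff^1$ be the space of pairs $(z,\lambda)$ with $\deg z<m$. Define
\[
F_\lambda(t,Z)=\lambda^{dn}F(t/\lambda^d,\,Z/\lambda^{n-b}),\qquad
\sigma_{z,\lambda}(t)=F_\lambda(t,z(t)).
\]
The monomial $t^iZ^j$ acquires the factor $\lambda^{d(n-i-jw)}$. So by Condition~W, $F_\lambda$ is a polynomial in $\lambda$. It equals $F$ at $\lambda=1$ and $F_0$ at $\lambda=0$. For every $\lambda$, the coefficient of $Z^d$ in $F_\lambda$ has degree $b$, and $\sigma_{z,\lambda}$ is monic of degree $n$.

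Let $s\in\Gm$ act on $A$ by
\[
s\cdot(z,\lambda)=\bigl(s^{n-b}z(t/s^d),\,s\lambda\bigr).
\]
The coefficient of $t^i$ in $z$ has weight $d(w-i)>0$, and $\lambda$ has weight $1$. We have
\begin{equation}\label{EQ:scaling}
\sigma_{s\cdot(z,\lambda)}(t)=s^{dn}\sigma_{z,\lambda}(t/s^d).
\end{equation}
Put $z_\lambda=\lambda^{n-b}z_0(t/\lambda^d)$, which is a polynomial in $t$ and $\lambda$, and let
\[
\iota\colon A'=\{(z,\lambda):\deg(z-z_\lambda)<r\}\hookrightarrow A.
\]
Then $A'\cong\Aff^{r+1}$ is cut out by $\kappa$ equations, is $\Gm$-stable, and contains the origin.

Let $\pi\colon\mathcal{X}\to A$ be the scheme of factorizations $\sigma_{z,\lambda}=u_1\cdots u_k$ with $u_j$ monic of degree $n_j$. It is a base change of the multiplication map on monic polynomials, so $\pi$ is finite. By \eqref{EQ:scaling}, the action lifts to $\mathcal{X}$ via $u_j\mapsto s^{dn_j}u_j(t/s^d)$. This identifies the part of $\mathcal{X}$ where $\lambda\ne0$ with $X\times\Gm$, and its restriction to $A'$ with $X_I\times\Gm$.

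Let $K$ be the sheaf on $A$ obtained by restricting $\pi_\ast\Ql$ to $\{\lambda\ne0\}$ and extending by zero. Then
\begin{equation}\label{EQ:K}
H^i_c(A,K)=H^i_c(X\times\Gm),\qquad H^i_c(A',\iota^\ast K)=H^i_c(X_I\times\Gm).
\end{equation}
We will compare these groups through $\iota^!K$. The first step is the standard contraction principle (see \cite{KL,Spr}), whose proof we recall.

\begin{lemma}[Contraction]\label{LEM:contraction}
The natural map $R\Gamma_c(A',\iota^!K)\to R\Gamma_c(A,K)$ is an isomorphism.
\end{lemma}

\begin{proof}
Let $V$ be $A$ or $A'$. Since the weights are positive, the action extends to a morphism $a\colon\Aff^1\times V\to V$ that sends $\{0\}\times V$ to the origin. Let $L$ be a constructible complex on $V$ whose pullbacks to $\Gm\times V$ under the action and the projection are isomorphic. We claim that the map $R\Gamma(V,L)\to L_0$ to the stalk at the origin is an isomorphism.

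By excision we may assume $L_0=0$. Then $a^\ast L\cong j_!\Ql\boxtimes L$, where $j\colon\Gm\to\Aff^1$ is the inclusion. Since $R\Gamma(\Aff^1,j_!\Ql)=0$, the K\"unneth formula gives $R\Gamma(\Aff^1\times V,a^\ast L)=0$. But $a$ is the identity on $\{1\}\times V$, so the identity of $R\Gamma(V,L)$ factors through this complex. The claim follows.

Now let $L$ be the Verdier dual of $K$, which is $\Gm$-equivariant. Applying the claim to $L$ and $\iota^\ast L$ shows that $R\Gamma(A,L)\to R\Gamma(A',\iota^\ast L)$ is an isomorphism. The lemma is the dual statement.
\end{proof}

For a morphism $f$ and a complex $M$ on its target, there is a canonical map
\[
\gamma_f(M)\colon f^\ast M\otimes f^!\Ql\to f^!M.
\]
It is compatible with composition, with \'etale localization, and with tensoring $M$ by a lisse sheaf. It is an isomorphism if $f$ is smooth. See \cite[\S8]{Sai}. As $A'$ and $A$ are smooth, we obtain a map
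\[
\gamma=\gamma_\iota(K)\colon\ \iota^\ast K[-2\kappa](-\kappa)\to\iota^!K.
\]

For a monic polynomial $\sigma$ over $\Fbar$, let $e(\sigma)$ be the number of roots of $\sigma$ that are not simple, counted with multiplicity. The next lemma is the main point of the proof.

\begin{lemma}[Local product structure]\label{LEM:product}
The map $\gamma$ is an isomorphism at every geometric point $(z,\lambda)$ of $A'$ with $e(\sigma_{z,\lambda})\le r$.
\end{lemma}

\begin{proof}
Fix such a point, and let $e\le r$ be the value of $e(\sigma_{z,\lambda})$ there. Let $Y$ be the scheme of triples $(z,\lambda,\sigma_0)$, where $(z,\lambda)\in A$ and $\sigma_0$ is a monic divisor of $\sigma_{z,\lambda}$ of degree $e$. Write $\sigma_1=\sigma_{z,\lambda}/\sigma_0$. Let $U\subseteq Y$ be the open set where $\sigma_1$ is square-free and coprime to $\sigma_0$. Multiplication of monic polynomials is \'etale at coprime pairs, so $U\to A$ is \'etale. Its image contains our point. Put $Y'=Y\times_AA'$ and $U'=U\times_AA'$, and write $\iota$ also for the inclusion $U'\to U$.

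Let $W$ be the scheme of triples $(y,\lambda,\sigma_0)$ with $\deg y<e$, with $\sigma_0$ monic of degree $e$, and with $\sigma_0\mid F_\lambda(t,y)$. It may be very singular. Divisibility of $F_\lambda(t,z)$ by $\sigma_0$ depends only on $z\bmod\sigma_0$, so we have a morphism
\[
g\colon Y\to W,\qquad (z,\lambda,\sigma_0)\mapsto(z\bmod\sigma_0,\ \lambda,\ \sigma_0).
\]
Division with remainder gives isomorphisms over $W$:
\begin{align*}
W\times\Aff^{m-e}&\cong Y, & z&=y+\sigma_0v, & \deg v&<m-e,\\
W\times\Aff^{r-e}&\cong Y', & z&=z_\lambda+\bigl((y-z_\lambda)\bmod\sigma_0\bigr)+\sigma_0v, & \deg v&<r-e.
\end{align*}
The second uses $e\le r$. Hence $g\colon U\to W$ and $g\circ\iota\colon U'\to W$ are both smooth.

Let $M$ be any constructible sheaf on $W$. Then $\gamma_g(M)$ and $\gamma_{g\circ\iota}(M)$ are isomorphisms, and $g^!\Ql$ is a shift and twist of $\Ql$. By compatibility with composition,
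\begin{equation}\label{EQ:transversal}
\gamma_\iota(g^\ast M)\text{ is an isomorphism on }U'.
\end{equation}

It remains to describe $K$ on $U$. Let $\bm e=(e_1,\dots,e_k)$ range over tuples with $0\le e_j\le n_j$ and sum $e$. Let $\mathcal{X}^0_{\bm e}\to U$ be the scheme of factorizations of $\sigma_0$ into monic polynomials of degrees $e_j$. It is pulled back from a finite $W$-scheme. Let $\mathcal{X}^1_{\bm e}\to U$ be the scheme of factorizations of $\sigma_1$ into monic polynomials of degrees $n_j-e_j$. It is finite \'etale, since $\sigma_1$ is square-free. Multiplying corresponding factors gives a finite morphism
\[
\coprod_{\bm e}\mathcal{X}^0_{\bm e}\times_U\mathcal{X}^1_{\bm e}\to\mathcal{X}\times_AU.
\]
It is bijective on geometric points because $\sigma_0$ and $\sigma_1$ are coprime. So it is a universal homeomorphism. The function $\lambda$ is also pulled back from $W$. By proper base change and the K\"unneth formula,
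\[
K\vert_U\cong\bigoplus_{\bm e}g^\ast M_{\bm e}\otimes L_{\bm e}
\]
for certain sheaves $M_{\bm e}$ on $W$ and lisse sheaves $L_{\bm e}$ on $U$. Now apply \eqref{EQ:transversal}.
\end{proof}

Let $\Sigma\subseteq A'$ be the closure of the locus where $e(\sigma_{z,\lambda})>r$.

\begin{lemma}[Many repeated roots]\label{LEM:codimension}
We have $\dim\Sigma\le r+1-\theta$.
\end{lemma}

\begin{proof}
We may assume $\theta>0$, so $r\ge2$. Fix $\lambda\in\Fbar$. It suffices to show that the $z$ with $e(\sigma_{z,\lambda})>r$ have codimension at least $\theta$ in the $r$-dimensional space $\{z:\deg(z-z_\lambda)<r\}$.

The discriminant of $F_\lambda$ with respect to $Z$ is a polynomial in $t$ and $\lambda$. By Condition~S it is nonzero for $\lambda=0$, and hence for some $\lambda\ne0$. The $F_\lambda$ with $\lambda\ne0$ differ only by rescaling, so it is nonzero for every $\lambda$. Let $a\in\Fbar[t]$ be the coefficient of $Z^d$ in $F_\lambda$. Let $S\subset\Fbar$ be the finite set of roots of $a$ and of the discriminant.

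Suppose $e(\sigma_{z,\lambda})>r$. Start from the repeated part of $\sigma_{z,\lambda}$, and repeatedly lower a multiplicity $\ge3$ by one or remove a double root. Each step lowers the degree by at most two. So $\sigma_{z,\lambda}$ has a divisor
\[
\Delta=\prod_i(t-c_i)^{\mu_i},\qquad c_i\text{ distinct},\quad\mu_i\ge2,\quad\deg\Delta\in\{r-1,r\}.
\]
There are finitely many choices for the $\mu_i$ and for those $c_i$ that lie in $S$. Fix one such choice.

For given $\Delta$, reduction modulo $\Delta$ is a surjective affine-linear map from our $r$-dimensional space onto $\prod_i\Fbar[t]/(t-c_i)^{\mu_i}$. We bound the codimension of the solutions of $F_\lambda(t,z)=0$ in each factor.

\emph{Case 1: $c_i\notin S$.} By Hensel's lemma there are only $d$ solutions, so the codimension is $\mu_i$.

\emph{Case 2: $c_i\in S$.} Let $v_i$ be the valuation at $c_i$, extended to an algebraic closure of $\Fbar((t-c_i))$, and factor $F_\lambda=a\prod_{j=1}^d(Z-\zeta_j)$ there. If $v_i(F_\lambda(t,z))\ge\mu_i$, then $v_i(z-\zeta_j)\ge(\mu_i-v_i(a))/d$ for some $j$. So the solutions lie in at most $d$ classes modulo $(t-c_i)^h$, where
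\[
h=\max\bigl(0,\ceil{(\mu_i-v_i(a))/d}\bigr)\le\mu_i.
\]
The codimension is therefore at least $(\mu_i-v_i(a))/d$.

Now let the points $c_i\notin S$ vary. Each lowers the codimension by at most one, and $\mu_i-1\ge\mu_i/2\ge\mu_i/d$. Since $\deg a=b$, the total codimension is at least $(\deg\Delta-b)/d\ge\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:cohomology}]
Recall that a complex $L$ lies in $\pD^{\le h}$ if the support of $\mathcal{H}^i(L)$ has dimension at most $h-i$ for all $i$. If such a complex is supported in dimension at most $\beta$, then
\begin{equation}\label{EQ:amplitude}
H^j_c(L)=0\qquad\text{for }j>h+\beta.
\end{equation}
Indeed, $\mathcal{H}^i(L)$ has compactly supported cohomology only in degrees at most $2\min(\beta,h-i)$, and this is at most $\beta+h-i$.

Since $K$ is a sheaf on a variety of dimension $m+1$, it lies in $\pD^{\le m+1}$. By Artin's vanishing theorem, upper-shriek restriction to the zero locus of one function sends $\pD^{\le h}$ into $\pD^{\le h+1}$ \cite[4.1.10]{BBD}. Hence $\iota^!K\in\pD^{\le m+1+\kappa}$. The complex $\iota^\ast K[-2\kappa]$ lies in the same category, because $\dim A'+2\kappa=m+1+\kappa$.

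Let $\Phi$ be the cone of $\gamma$. Then $\Phi\in\pD^{\le m+1+\kappa}$, and $\Phi$ is supported on $\Sigma$ by Lemma~\ref{LEM:product}. By Lemma~\ref{LEM:codimension} and \eqref{EQ:amplitude},
\[
H^j_c(A',\Phi)=0\qquad\text{for }j>2\kappa+2r+2-\theta.
\]
So $\gamma$ induces an isomorphism
\[
H^i_c(A',\iota^\ast K)(-\kappa)\to H^{i+2\kappa}_c(A',\iota^!K)
\]
for $i>2r+3-\theta$. Compose it with the map in Lemma~\ref{LEM:contraction}, and use \eqref{EQ:K}. Both maps are defined over $\FF_q$, so the result commutes with Frobenius.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:general}]
Katz \cite[Theorem~12]{Kat} proves that if $V\subseteq\Aff^N$ is defined by $R\ge1$ equations of degree at most $\delta$, then $\sum_i\dim H^i_c(V)\le3(\delta+2)^{N+R}$. Each of $X$ and $X_I$ is defined by $n$ such equations in at most $n+m$ variables. So each of $X\times\Gm$ and $X_I\times\Gm$ has total Betti number at most $6(\delta+2)^{2n+m}$.

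By the Grothendieck--Lefschetz trace formula, the quantity
\[
(q-1)\bigl(\#X_I(\FF_q)-q^{-\kappa}\#X(\FF_q)\bigr)
\]
is the alternating sum, over $i\in\mathbb{Z}$, of the difference between the traces of Frobenius on $H^i_c(X_I\times\Gm)$ and $H^{i+2\kappa}_c(X\times\Gm)(\kappa)$. The terms with $i>2r+3-\theta$ vanish by Theorem~\ref{THM:cohomology}. By Deligne's theorem \cite{Del}, the eigenvalues on both groups have absolute value at most $q^{i/2}$. So the quantity has absolute value at most
\[
12(\delta+2)^{2n+m}q^{r+(3-\theta)/2}.
\]
Divide by $(q-1)q^r\ge q^{r+1}/2$.
\end{proof}

\section{The quadratic case}\label{SEC:quadratic}

We return to the notation of the introduction, so $q$ is odd. Until \S\ref{SUB:corollary}, assume that $BD$ is not a constant times a square.

\begin{lemma}\label{LEM:G}
The function $G$ is rational, with no pole in $\abs{T}<1$. It satisfies $G(T)\ll4^n$ for $\abs{T}\le q^{-1/2}$, and $G(\pm1/q)\ge\frac12\,3^{-n}$.
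\end{lemma}

\begin{proof}
For a monic prime $P$, put $\abs{P}=q^{\deg P}$. Let $\chi(P)$ be $1$, $-1$ or $0$ according as $P$ is split, inert or ramified in $\FF_q(t)(\sqrt{BD})$. This is a quadratic extension with constant field $\FF_q$. By Weil's theorem,
\[
L(T)=\prod_P\bigl(1-\chi(P)T^{\deg P}\bigr)^{-1}
\]
is a polynomial of degree at most $n$ whose inverse roots have absolute value at most $q^{1/2}$.

The function $\rho$ is multiplicative. Define $E_P$ by
\[
\sum_{j\ge0}\rho(P^j)x^j=\frac{1+x}{1-\chi(P)x}\,E_P(x).
\]
If $P\mid B$, then $P\nmid D$, so the left side is $1$ and $E_P=(1+x)^{-1}$.

Suppose $P\nmid B$, and let $P^v$ exactly divide $D$. For $j\le v$ we have $\rho(P^j)=\abs{P}^{\floor{j/2}}$. For $j>v$ we have $\rho(P^j)=0$ if $v$ is odd, and $\rho(P^j)=(1+\chi(P))\abs{P}^{v/2}$ if $v$ is even. Writing $y=\abs{P}x^2$, we obtain
\[
E_P(x)=
\begin{cases}
1+y+\dots+y^{h} & \text{if }v=2h+1,\\
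(1-\chi(P)x)(1+y+\dots+y^{h-1})+y^h & \text{if }v=2h.
\end{cases}
\]
In particular $E_P=1$ if $v\le1$. Since $\prod_P(1+T^{\deg P})=(1-qT^2)/(1-qT)$, it follows that
\[
G(T)=(1-qT^2)\,(1+T)^{-b}\,L(T)\prod_{P\mid D}E_P(T^{\deg P}).
\]
This proves the first assertion.

If $\abs{T}\le q^{-1/2}$, then $\abs{L(T)}\le2^n$ and $\abs{E_P(T^{\deg P})}\le v+1\le2^v$. Hence $G(T)\ll4^n$.

Now take $T=\pm1/q$. The polynomial $L$ is real and has no zero between $0$ and $T$, so $L(T)\ge(1-q^{-1/2})^n$. We have $E_P(T^{\deg P})\ge1$ if $v$ is odd. At the remaining primes $P\mid D$, of which there are at most $n/2$, we have $E_P(T^{\deg P})\ge1-q^{-1}$. Finally,
\[
(1-qT^2)(1+T)^{-b}\ge\tfrac23\cdot\tfrac34,\qquad (1-q^{-1/2})(1-q^{-1})^{1/2}>\tfrac13
\]
for $q\ge3$. The lower bound follows.
\end{proof}

Let $R_j$ be the sum of $\rho(u)$ over monic $u$ of degree $j$, and write $R_j=G(1/q)q^j+\xi_j$. Then
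\begin{equation}\label{EQ:remainder}
\Xi(T):=\sum_{j\ge0}\xi_jT^j=\frac{G(T)-G(1/q)}{1-qT}.
\end{equation}
By Lemma~\ref{LEM:G}, $\Xi$ is holomorphic for $\abs{T}<1$ and is $O(4^n)$ on the circle $\abs{T}=q^{-1/2}$. Cauchy's estimate gives
\begin{equation}\label{EQ:xi}
\xi_j\ll4^nq^{j/2}.
\end{equation}

Let $\tau_j(f)$ be the number of monic divisors of $f$ of degree $j$. For $0\le j\le n$, put $j'=\min(j,n-j)$.

\begin{lemma}\label{LEM:each-degree}
For every non-polar interval $I$ of length $r$ and every $0\le j\le n$,
\[
\sum_{z\in I}\tau_j(D-Bz^2)=q^r\bigl(G(1/q)+q^{-j'}\xi_{j'}\bigr)+O(32^nq^{3r/4+1}).
\]
\end{lemma}

\begin{proof}
Write $I=z_0+\OK_{<r}$. We have $\deg z_0\le m$. Let $c$ be the coefficient of $t^m$ in $z_0$; it is zero unless $n=b+2m$. Since $I$ is non-polar, $D-Bc^2t^{2m}$ has degree $n$. Let $c_0$ be its leading coefficient, and put
\[
F(t,Z)=c_0^{-1}\bigl(D-B(ct^m+Z)^2\bigr).
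\]
This has the form required in \S\ref{SEC:framework}, with $d=2$ and the same $n$, $b$ and $m$. Condition~W holds, since $w=m$ if $c\ne0$. If $D_n$ and $B_b$ are the leading coefficients of $D$ and $B$, then
\[
F_0=c_0^{-1}\bigl(D_nt^n-B_bt^b(ct^m+Z)^2\bigr).
\]
Its discriminant is $4c_0^{-2}D_nB_bt^{n+b}\ne0$, so Condition~S holds.

Apply Theorem~\ref{THM:general} to the interval $I-ct^m$, with $\bm n=(j,n-j)$. Here $\delta=2$, $m\le(n+1)/2$ and $\theta\ge(r-2)/2$. We get
\[
\sum_{z\in I}\tau_j(D-Bz^2)=q^{r-m}\sum_{z\in ct^m+\OK_{<m}}\tau_j(D-Bz^2)+O(32^nq^{3r/4+1}).
\]
On the right, $D-Bz^2$ has degree $n$, so we may replace $\tau_j$ by $\tau_{j'}$. We have $j'\le\floor{n/2}\le m$. So $ct^m+\OK_{<m}$ meets each residue class modulo a polynomial of degree $j'$ in exactly $q^{m-j'}$ elements. The sum on the right is therefore $q^{m-j'}R_{j'}$.
\end{proof}

Let $s=\pm1$ with $s^n=1$, so that $s^j=s^{j'}$. Each integer in $[0,n/2)$ occurs exactly twice as $j'$. By \eqref{EQ:xi},
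\[
\sum_{j=0}^ns^jq^{-j'}\xi_{j'}=2\,\Xi(s/q)+O(4^nq^{-n/4}).
\]
Since $r\le(n+1)/2$, we have $q^{r-n/4}\le q^{r/2+1/4}$. Summing Lemma~\ref{LEM:each-degree} over $j$ thus gives
\begin{equation}\label{EQ:signed}
\sum_{z\in I}\sum_{j=0}^ns^j\tau_j(D-Bz^2)
=q^r\Bigl(G(1/q)\sum_{j=0}^ns^j+2\,\Xi(s/q)\Bigr)+O(64^nq^{3r/4+1}).
\end{equation}

\subsection{Proof of Theorem~\ref{THM:main}}

For $z\in I$, the polynomial $f=D-Bz^2$ has degree $n$. We count the solutions of $x^2-\alpha y^2=f$ with $\deg x,\deg y\le\ceil{n/2}$.

\emph{Case 1: $\eta=1$.} The substitution $(x,y)\mapsto(x+\sqrt\alpha\,y,\ x-\sqrt\alpha\,y)$ identifies the solutions with the factorizations of $f$ into two polynomials of degree at most $\ceil{n/2}$. There are $\nu(q-1)\tau_{\floor{n/2}}(f)$ of these. By Lemma~\ref{LEM:each-degree} and \eqref{EQ:xi},
\[
N(D,I)=\nu(q-1)G(1/q)\,q^r+O\bigl(4^nq^{r+1-(n-1)/4}+32^nq^{3r/4+2}\bigr).
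\]
This suffices, since $(n-1)/4\ge(r-1)/2$.

\emph{Case 2: $\eta=-1$.} Now $n$ is even. The solutions correspond to the elements $x+\sqrt\alpha\,y\in\FF_{q^2}[t]$ of norm $f$, and the degree condition is automatic. Primes of even degree split in $\FF_{q^2}[t]$, and primes of odd degree are inert. The norm $\FF_{q^2}^\times\to\FF_q^\times$ is onto, with fibers of size $q+1$. So the number of solutions is
\[
(q+1)\sum_{j=0}^n(-1)^j\tau_j(f).
\]
Use \eqref{EQ:signed} with $s=-1$. Here $\sum_{j=0}^ns^j=1$, and $2\,\Xi(-1/q)=G(-1/q)-G(1/q)$ by \eqref{EQ:remainder}. Hence
\[
N(D,I)=(q+1)G(-1/q)\,q^r+O(64^nq^{3r/4+2}).
\]

In both cases $\mathfrak{S}\ge3^{-n}$, by Lemma~\ref{LEM:G} and the inequality $q-\eta\ge2$. \qed

\subsection{Proof of Theorem~\ref{THM:divisor}}

Take $s=1$ in \eqref{EQ:signed}. By \eqref{EQ:remainder}, we have $\Xi(1/q)=-G'(1/q)/q$. \qed

\subsection{Proof of Corollary~\ref{COR:linnik}}\label{SUB:corollary}

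Suppose first that $BD$ is a constant times a square. Since $B$ is coprime to $D$ and has degree at most $1$, it must be constant. So $D=cS^2$ with $c\in\FF_q^\times$ and $S\in\OK$. Write $c=x_0^2-\alpha y_0^2$ with $x_0,y_0\in\FF_q$. Then $(x_0S,y_0S,0)$ is a solution.

Otherwise Theorem~\ref{THM:main} applies. Assume $\eps n\ge9$, and let $r\ge\floor{\eps n}$. Since $q\ge2^{32/\eps}$, the ratio of the error term to the main term is
\[
\ll192^nq^{2-r/4}\le192^nq^{(9-\eps n)/4}\le192^n\,2^{72/\eps-8n}=2^{72/\eps}(3/4)^n.
\]
This is the asymptotic formula. The interval $\OK_{<\floor{\eps n}}$ is non-polar, because $\floor{\eps n}\le\floor{n/2}\le m$. For $n$ large in terms of $\eps$, it therefore contains the $z$-coordinate of a solution. \qed

\end{document}
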